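# Subcomplexes of aspherical 2-complexes are aspherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Whitehead's asphericity conjecture: every connected subcomplex $K$ of an aspherical 2-complex $L$ is aspherical. More strongly, the kernel of $\pi_1K\to\pi_1L$ is locally indicable. Consequently all labeled oriented tree complexes and all ribbon disc exteriors are aspherical, and their groups are locally indicable. The proof is an elementary reduction to the recent theorem that nonsingular systems of equations over groups are solvable. A proof of that theorem is included.

## 1. Introduction

In 1941 Whitehead [W2] asked whether every connected subcomplex of an aspherical 2-complex is aspherical. We answer this affirmatively. A *2-complex* is a CW complex of dimension at most two, possibly infinite. A group is *locally indicable* if each of its nontrivial finitely generated subgroups maps onto $\mathbb Z$.

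**Theorem A.** *Let $K$ be a connected subcomplex of an aspherical 2-complex $L$. Then $K$ is aspherical, and $\ker(\pi_1K\to\pi_1L)$ is locally indicable.*

**Corollary B.** *Suppose that a presentation with $n$ generators and $n-d$ relators defines a group that is normally generated by $d$ elements. Then the presentation complex is aspherical and the group is locally indicable.*

A *labeled oriented tree* (LOT) is a finite oriented tree whose edges are labeled by its vertices. Its presentation has the vertices as generators, and a relation $xz=zy$ for each edge from $x$ to $y$ labeled $z$. The resulting complexes have been the main test case for Whitehead's question.

**Corollary C.** *Every LOT complex is aspherical and has locally indicable fundamental group. The same holds for the exterior of every ribbon disc in $B^4$ and of every ribbon concordance between knots in $S^3$.*

### Previous results

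Asphericity of $K$ was known when $K$ has one 2-cell or $\pi_1K$ is finite, abelian or free (Cockcroft [C]). It was also known when $\pi_1K$ has no nontrivial perfect subgroup (Adams [A]), and more generally no nontrivial finitely generated perfect subgroup (Howie [H1]). Ivanov [I] recently proved it when $\pi_1K$ is the group of a compact 3-manifold. Howie [H4] reduced the question to a finite and an infinite case; Theorem A covers both. Solutions have been announced before, by Pasku and by Kawauchi, but the current literature [BaM, HR3, I] treats the question as open, and we do not use those announcements.

For LOTs, Howie [H5] proved local indicability in diameter at most three, and Barreto and Minian [BM] gave further sufficient conditions. Harlander and Rosebrock proved that LOTs with injective labeling are aspherical [HR1], and that the compressed ones are vertex aspherical [HR2]. Local indicability was open even for injective LOTs [HR3].

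We use one substantial earlier result. A family of elements $w_i\in A*F(X)$ is *nonsingular* if the vectors of exponent sums of the letters of $X$ in the $w_i$ are linearly independent over $\mathbb Q$.

**Theorem E** (OpenAI [O, Theorem 1.1]). *For every group $A$ and every nonsingular family $(w_i)$, the map $A\to (A*F(X))/\langle\!\langle w_i\rangle\!\rangle$ is injective.*

This is the Kervaire–Laudenbach–Howie conjecture [H2]. It is stated in [O] for finite systems. The general case follows because each element of the normal closure involves finitely many equations and unknowns. Since [O] has not been refereed, we give its proof in the Appendix. No originality is claimed there.

### What is new

Theorem E shows that a rationally acyclic *subcomplex* of a contractible 2-complex is simply connected. A finitely generated *subgroup* with finite abelianization, however, need not be carried by such a subcomplex. Our contribution, in Sections 2 and 3, is to close this gap.

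Such a subgroup is certified by finitely many conjugates of relators. We filter the relators by how often they are used, and simplify the presentation by Whitehead automorphisms and by splitting generators. When no simplification is possible, an Euler characteristic count produces a subpresentation with equally many generators and relators. Theorem E allows us to delete it, and this is a further simplification.

The cut vertex argument goes back to Whitehead [W1], and the use of labeled graphs to Stallings [S]. Unfolding, and counting by highest and lowest elements, are inspired by work on one-relator groups by Louder–Wilton [LW1, LW2] and Helfer–Wise [HW]. Collapsing the subcomplexes that obstruct a curvature count is in the spirit of [HR2].

## 2. An ordering lemma

Graphs in this section are finite and have no loops; multiple edges are allowed. A graph is *nonseparable* if it is connected, has at least two vertices, and remains connected after deleting any one vertex. A linear order on its vertices is *bipolar* if every vertex other than the least and the greatest has both a smaller and a greater neighbor.

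Every nonseparable graph has a bipolar order, or $st$-numbering [LEC]. We need one order that works for a whole filtration.

**Lemma 2.1.** *Let $\Lambda_1\supseteq\Lambda_2\supseteq\cdots$ be graphs, eventually empty, all of whose components are nonseparable. Then some linear order on the vertices of $\Lambda_1$ restricts to a bipolar order on every component of every $\Lambda_j$.*

*Proof.* Call an order on a component $C$ of $\Lambda_j$ *good* if it is bipolar on $C$ and on every component of every $\Lambda_i$, $i>j$, contained in $C$. We show by downward induction on $j$ that, for any distinct vertices $s,t$ of $C$, there is a good order with least element $s$ and greatest element $t$. Concatenating good orders on the components of $\Lambda_1$ then proves the lemma.

Call the components of $\Lambda_{j+1}$ contained in $C$ *clusters*. They are pairwise disjoint. Consider linearly ordered sets $U$ of vertices of $C$ such that:

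1. the least element is $s$, the greatest is $t$, and every other element has both a smaller and a greater $C$-neighbor in $U$;
2. every cluster either meets $U$ in at most one vertex, or lies in $U$ and inherits a good order.

Such a set exists. If $s$ and $t$ lie in one cluster, take that cluster, ordered by induction. Otherwise take $\{s,t\}$. It suffices to enlarge any such $U$ that is not all of $C$.

An *ear* is a simple path in $C$ with distinct ends in $U$, at least one interior vertex, and no interior vertex in $U$. Ears exist, because nonseparability forces every component of $C-U$ to have two distinct neighbors in $U$. Choose an ear $P$ with the fewest edges outside $\Lambda_{j+1}$.

We claim that if a cluster $B$ contains an interior vertex of $P$, then the vertices of $B$ in $U\cup P$ are exactly those of a subpath of $P$ lying in $B$. By (2) there are two cases.

* Suppose $B\cap U=\emptyset$. Replace the part of $P$ between its first and last vertices in $B$ by a simple path in $B$. The result is an ear. By minimality, the replaced part already lay in $\Lambda_{j+1}$, hence in $B$.
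* Suppose $B\cap U=\{u\}$. Traverse $P$ from an end other than $u$, and let $v$ be its first vertex in $B$. Replace the part after $v$ by a simple path in $B$ from $v$ to $u$. The result is an ear. By minimality, the replaced part already lay in $B$, and so it ended at $u$.

This proves the claim.

Let $p<q$ be the ends of $P$, and list its vertices from $p$ to $q$. Whenever one of the subpaths in the claim has distinct ends $v,w$, in that order, replace it in the list by its whole cluster, in a good order from $v$ to $w$. The new list still begins with $p$ and ends with $q$, and its other entries are outside $U$. Insert these other entries, in order, immediately after $p$ in $U$.

Every new vertex has a smaller and a greater neighbor, either along $P$ or within its cluster. So (1) holds, and (2) follows from the claim. ∎

## 3. Local indicability

Relators are regarded as indexed families. Call a triple $(X,R,S)$ *admissible* if

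* $\langle X\mid R\rangle$ is a presentation, possibly infinite, of the trivial group;
* the exponent sum vectors of the members of $R$ are linearly independent over $\mathbb Q$;
* $S$ is a subfamily of $R$.

We always replace relators by cyclically reduced conjugates. By independence, none is empty.

**Theorem 3.1.** *If $(X,R,S)$ is admissible, then $G=\langle X\mid S\rangle$ is locally indicable.*

The proof occupies this section.

### Step 0. A minimal witness

A *witness* consists of:

* an admissible triple $(X,R,S)$;
* a finitely generated subgroup $H\le F(X)$ with nontrivial image in $G=\langle X\mid S\rangle$;
* a finite list $\mathcal L$ of pairs $(r,g)\in S\times F(X)$ such that the elements $grg^{-1}$ lie in $H$ and their classes span $H_1(H;\mathbb Q)$.

Suppose the theorem fails. Then some $G$ has a nontrivial finitely generated subgroup with finite abelianization. Let $u_1,\dots,u_n\in F(X)$ represent generators of this subgroup. There are words $v_1,\dots,v_n$ in $n$ letters, with independent exponent sum vectors, such that each $v_i(u_1,\dots,u_n)$ is trivial in $G$. Write each of these elements as a product of elements $(grg^{-1})^{\pm1}$ with $r\in S$, and let $\mathcal L$ list the pairs used.

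Let $H$ be generated by the $u_i$ and the listed conjugates. The quotient of $H_1(H;\mathbb Q)$ by the listed conjugates is spanned by the $n$ classes of the $u_i$, which satisfy $n$ independent relations. It is therefore zero, and we have a witness.

In any witness $\mathcal L$ is nonempty, because $H$ is a nontrivial free group. The *multiplicity* of $r\in S$ is the number of entries of $\mathcal L$ with first coordinate $r$. For $j\ge1$, let $S_j$ be the finite family of relators of multiplicity at least $j$. Thus
$$S_1\supseteq S_2\supseteq\cdots,\qquad |\mathcal L|=\sum_{j\ge1}|S_j|. \tag{1}$$
Put
$$c_j=2\sum_{r\in S_j}|r|-\#\{x\in X: x\text{ or }x^{-1}\text{ occurs in a member of }S_j\}.$$
The *complexity* of the witness is the finitely supported sequence $(c_j)$ of nonnegative integers. Compare two such sequences at the **largest** index where they differ. This is a well-ordering.

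Note that deleting a letter from a word of $S_j$ lowers the expression defining $c_j$. Hence so does deleting several letters or a whole word.

Fix a witness of least complexity, the minimum being taken over all admissible triples. We shall derive a contradiction.

### Step 1. The Whitehead graphs are nonseparable

A *corner* of a cyclic word is a position between consecutive letters $b,b'$. A word of length one has one corner. The Whitehead graph $\Lambda_j$ has vertices $x$ and $x^{-1}$ for each generator $x$ occurring in $S_j$. It has an edge joining $b^{-1}$ to $b'$ for each corner of each member of $S_j$. These graphs are nested. They have no isolated vertices, and no loops since the relators are cyclically reduced.

**Lemma 3.2.** *Every component $C$ of $\Lambda_j$ is nonseparable, and its vertex set is closed under inversion.*

*Proof.* Let $a$ be a vertex of $C$. The graph $C-a$ is nonempty. Both assertions follow if we show that each of its components contains $a^{-1}$.

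Suppose a component $D$ does not. Let $\epsilon$ be the indicator function of the vertex set of $D$ on $X^{\pm1}$, so that $\epsilon(a)=\epsilon(a^{-1})=0$. The formula
$$\varphi(b)=a^{\epsilon(b)}\,b\,a^{-\epsilon(b^{-1})}\qquad(b\in X^{\pm1})$$
defines an automorphism of $F(X)$. Applying it to the witness, and cyclically reducing the relators, gives a witness with the same multiplicities.

On a cyclic word, $\varphi$ inserts $a^{\epsilon(b')-\epsilon(b^{-1})}$ at the corner between $b$ and $b'$. For a member of $S_j$, this exponent is nonzero only at corners joining $D$ to $a$. There are two possibilities.

* If $b=a^{-1}$ and $b'\in D$, the inserted $a$ cancels $b$.
* If $b^{-1}\in D$ and $b'=a$, the inserted $a^{-1}$ cancels $b'$.

Distinct corners cancel distinct letters. So the members of $S_j$ change only by deletion of letters. At least one letter is deleted, because $D$ is adjacent to $a$. Therefore $c_j$ decreases, and no $c_i$ with $i>j$ increases. This contradicts minimality. ∎

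By closure under inversion, all letters of a given member of $S_j$ lie in one component of $\Lambda_j$. Each component $C$ of $\Lambda_j$ therefore determines a finite subpresentation
$$\langle X_C\mid S_C\rangle,\qquad S_C\subseteq S_j,$$
where $X_C^{\pm1}$ is the vertex set of $C$. Components at different levels $j$ are regarded as different. For fixed $j$ the families $S_C$ partition $S_j$.

Using Lemma 2.1, fix an order on the vertices of $\Lambda_1$ that is bipolar on every component of every $\Lambda_j$. For a vertex $a$, let $\mu(a)$ be the number of $j\geq 1$ for which $a$ has both a smaller and a greater neighbor in $\Lambda_j$. Since the graphs are nested, these $j$ are $1,\dots,\mu(a)$. In each component exactly two vertices lack this property, so
$$\sum_a\mu(a)=\sum_{j\ge1}\ \sum_{C\subseteq\Lambda_j}\bigl(2|X_C|-2\bigr). \tag{2}$$

### Step 2. Splitting a generator

Consider the covering of the rose on $X$ corresponding to $H$. Each entry $(r,g)$ of $\mathcal L$ gives a closed path reading $r$ from the vertex $Hg$. Call these the *listed loops*. Choose a finite connected subgraph $\Gamma$ that contains the base vertex and the listed loops and has fundamental group $H$. The listed loops span $H_1(\Gamma;\mathbb Q)$. The oriented edges leaving any vertex of $\Gamma$ have distinct labels in $X^{\pm1}$.

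Fix a vertex $a=x^{\pm1}$ of $\Lambda_1$, where $x\in X$. The edges of $\Lambda_1$ at $a$ correspond bijectively to the occurrences of $x^{\pm1}$ in the members of $S_1$. An occurrence of $a$ corresponds to the corner before it, and an occurrence of $a^{-1}$ to the corner after it. Call an occurrence *low* or *high* according as the other end of this edge of $\Lambda_1$ is smaller or greater than $a$. This depends only on the position in the relator, and not on a choice of listed loop.

Let $E^-(a)$ be the set of edges of $\Gamma$ traversed by some listed loop at a low occurrence. Define $E^+(a)$ in the same way using high occurrences. Put
$$t(a)=|E^-(a)\cap E^+(a)|.$$

**Lemma 3.3.** *For every vertex $a$ of $\Lambda_1$ we have $t(a)\ge\mu(a)$.*

*Proof.* Suppose $t(a)<j=\mu(a)$. Introduce a new generator $x'$. Replace $x$ by $x'$ at every high occurrence, keeping the sign, and add the relator $x'x^{-1}$ to both $S$ and $R$.

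These are Tietze transformations, so neither presented group changes. The new exponent sum vectors are independent. Indeed, setting $x'=x$ recovers the old vectors and kills only the additional nonzero vector of $x'x^{-1}$. Thus the new triple is admissible.

Form a graph $\Gamma'$ from $\Gamma$ as follows. Relabel each edge of $E^+(a)\setminus E^-(a)$ by $x'$. To each edge of $E^+(a)\cap E^-(a)$, add a parallel edge labeled $x'$. Labels leaving each vertex remain distinct, so $H'=\pi_1\Gamma'$ is a subgroup of $F(X\cup\{x'\})$. Setting $x'=x$ maps $H'$ onto $H$. Hence $H'$ has nontrivial image in $G$.

Each listed loop lifts to a closed path in $\Gamma'$ reading the modified relator. The kernel of $H_1(\Gamma';\mathbb Q)\to H_1(\Gamma;\mathbb Q)$ is spanned by the $t(a)$ new bigons, each of which reads $x'x^{-1}$. The lifted loops and these bigons therefore span $H_1(\Gamma';\mathbb Q)$. Joining them to the base vertex gives a new witness. In it the old relators keep their multiplicities, and $x'x^{-1}$ has multiplicity $t(a)<j$.

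For $i\ge j$, the total length of $S_i$ is therefore unchanged, and the number of generators occurring in it does not decrease. For $i=j$ that number increases, because $S_j$ has both a low and a high occurrence. So the complexity decreases, a contradiction. ∎

### Step 3. The count

**Lemma 3.4.** *Some component $C$ of some $\Lambda_j$ satisfies $|S_C|\ge|X_C|$.*

*Proof.* Let $\Gamma_0\subseteq\Gamma$ be the union of the listed loops. It is nonempty, and each of its vertices $y$ has valence $d(y)\ge2$.

Let $e\in E^-(a)\cap E^+(a)$. Orient $e$ so that it reads $a$, and let $y$ be its initial vertex. The corner of a low occurrence on $e$ supplies an edge of $\Gamma_0$ leaving $y$ with label smaller than $a$. A high occurrence supplies one with label greater than $a$. So among the oriented edges of $\Gamma_0$ leaving $y$, the edge $e$ has neither the least nor the greatest label.

The pair $(a,e)$ is determined by this oriented edge. Consequently
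$$\sum_a t(a)\le\sum_{y}\bigl(d(y)-2\bigr)=-2\chi(\Gamma_0)\le 2b_1(\Gamma_0)-2.$$
Also $b_1(\Gamma_0)\le b_1(\Gamma)\le|\mathcal L|$. Combining these inequalities with (1), (2) and Lemma 3.3 gives
$$\sum_{j}\sum_{C\subseteq\Lambda_j}\bigl(|X_C|-1\bigr)\ \le\ |\mathcal L|-1\ <\ \sum_j\sum_{C\subseteq\Lambda_j}|S_C|.$$
Hence $|S_C|>|X_C|-1$ for some $C$. ∎

### Step 4. Deleting a balanced subpresentation

Take $C\subseteq\Lambda_j$ as in Lemma 3.4. The exponent sum vectors of $S_C$ are independent and lie in $\mathbb Q^{X_C}$, so they form a basis of that space. It follows that the vectors of $R\setminus S_C$ remain independent after the coordinates in $X_C$ are discarded.

Thus $R\setminus S_C$ is a nonsingular family over the group $A=\langle X_C\mid S_C\rangle$, in the unknowns $X\setminus X_C$. By Theorem E, $A$ embeds in $\langle X\mid R\rangle=1$. So $A$ is trivial. Since $S_C\subseteq S$, every generator in $X_C$ is trivial in $G$.

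Discard the generators $X_C$ and the relators $S_C$, and delete the letters of $X_C^{\pm1}$ from all other relators. By what we have just shown, the resulting triple is admissible and defines the same group $G$.

Let $H'$ be the image of $H$ in $F(X\setminus X_C)$. It has the same nontrivial image in $G$ as $H$. The map $H_1(H;\mathbb Q)\to H_1(H';\mathbb Q)$ is onto and kills the listed conjugates of members of $S_C$. The images of the other entries of $\mathcal L$ therefore give a witness, in which the surviving relators keep their multiplicities.

Every $S_i$ has changed only by deletion of letters and words, and $S_j$ has lost at least one word. The complexity has decreased. This contradiction proves Theorem 3.1. ∎

## 4. Asphericity

The next lemma is due to Howie [H3]. We include a proof.

**Lemma 4.1.** *A connected 2-complex $K$ with $H_2(K;\mathbb Z)=0$ and locally indicable fundamental group $G$ is aspherical.*

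*Proof.* It suffices to show that $H_2(Z)=0$ for every finite subcomplex $Z$ of the universal cover $\widetilde K$. For $H\le G$, let $Z_H$ be the image of $Z$ in $H\backslash\widetilde K$. Then $H_2(Z_G)=0$, because second homology injects under inclusions of 2-complexes.

Among the subgroups $H$ with $H_2(Z_H)=0$, choose one for which $Z_H$ has the most cells. Only finitely many elements of $H$ carry a cell of $Z$ to a cell of $Z$. Replacing $H$ by the subgroup they generate does not change $Z_H$.

Suppose $H\ne1$, and let $N$ be the kernel of a surjection $H\to\mathbb Z$. The cellular chain groups of $N\backslash HZ$ are free $\mathbb Z[t^{\pm1}]$-modules, and setting $t=1$ gives the chain complex of $Z_H$. A nonzero 2-cycle, divided by the largest possible power of $t-1$, would give a nonzero 2-cycle of $Z_H$. So $H_2(N\backslash HZ)=0$, and hence $H_2(Z_N)=0$.

One of the chosen generators of $H$ is outside $N$. Since $G$ acts freely on cells, $Z_N$ has more cells than $Z_H$, a contradiction. Thus $H=1$ and $H_2(Z)=0$. ∎

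**Proof of Theorem A.** The universal cover $\widetilde L$ is contractible. Let $K'$ be a component of the preimage of $K$. It is a covering of $K$ with fundamental group $\ker(\pi_1K\to\pi_1L)$.

A maximal tree of $\widetilde L$ gives a presentation $\langle X\mid R\rangle$ of the trivial group, with one relator for each 2-cell. Its exponent sum vectors are independent because $H_2(\widetilde L;\mathbb Q)=0$. Let $S$ correspond to the 2-cells of $K'$. By Theorem 3.1, the group
$$\langle X\mid S\rangle=\pi_1\bigl(K'\cup\widetilde L^{(1)}\bigr)$$
is locally indicable. It contains $\pi_1K'$ as a free factor, so $\pi_1K'$ is locally indicable.

Finally $H_2(K')\subseteq H_2(\widetilde L)=0$. By Lemma 4.1, $K'$ is aspherical, and hence so is $K$. ∎

**Proof of Corollary B.** Attach $d$ two-cells along normal generators. The result is a finite simply connected 2-complex of Euler characteristic one, so it is contractible. Apply Theorem A. ∎

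**Proof of Corollary C.** A LOT presentation has one more generator than relators, and its generators are all conjugate. So Corollary B applies with $d=1$. Ribbon disc exteriors are homotopy equivalent to LOT complexes [H5].

A ribbon concordance exterior is obtained from a thickened knot exterior by attaching 1- and 2-handles [G], so it has the homotopy type of a finite 2-complex. It is a homology circle, and its group is normally generated by a meridian. Corollary B again applies with $d=1$. ∎

## Appendix. Proof of Theorem E

This appendix follows the argument of [O].

### A.1. Spectral phase

For $a\in A$, define a unitary operator on $\ell^2A$ by $\rho(a)\delta_b=\delta_{ba}$. These operators generate a von Neumann algebra $\mathcal M$ with faithful normal trace $T\mapsto\langle T\delta_1,\delta_1\rangle$. Let $\operatorname{Tr}$ be the induced trace on $M_d(\mathcal M)$, with $\operatorname{Tr}1=d$.

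Put $\theta(e^{2\pi it})=t$ for $0\le t<1$. For a unitary $U\in M_d(\mathcal M)$, define $\ell(U)=\operatorname{Tr}\theta(U)$. This is invariant under unitary conjugation and additive on direct sums.

**Lemma A.1.**

1. *$\ell(U)\ge0$, with equality only for $U=1$. Also $\ell(e^{2\pi i\varepsilon}U)\to\ell(U)$ as $\varepsilon\downarrow0$.*
2. *$\ell(UV)\le\ell(U)+\ell(V)$.*
3. *If $U\in\mathrm U(d)$ is conjugate to $U^{-1}$, then $\ell(U)=(d-\dim\operatorname{Fix}U)/2$.*
4. *Suppose $U$ cyclically permutes $d$ coordinates, with unitary weights in $\mathcal M$ whose product around the cycle is $h$. Then $\ell(U)=(d-1)/2+\ell(h)$.*

*Proof.* Part (1) follows from faithfulness, right continuity of $\theta$, and dominated convergence. Part (3) follows from $\theta(z)+\theta(z^{-1})=1$ for $z\ne1$.

For (4), conjugate by a diagonal unitary to make every weight equal to $e^{2\pi i\theta(h)/d}$. Diagonalizing the cyclic permutation gives the direct sum of the operators $e^{2\pi i(\theta(h)+p)/d}$ for $0\le p<d$. Now add their phases.

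For (2), put $U_s=Ue^{2\pi is\theta(V)}$. Let $f$ be a smooth function on the circle, and let $f'$ be its derivative with respect to $t$. Then
$$\frac d{ds}\operatorname{Tr}f(U_s)=\operatorname{Tr}\bigl(f'(U_s)\theta(V)\bigr).$$
This holds for $f(z)=z^n$ by cyclicity of the trace, and in general by Fourier expansion. If $f$ is real and $f'\le1$, then positivity of $\theta(V)$ gives
$$\operatorname{Tr}f(UV)\le\operatorname{Tr}f(U)+\ell(V).$$
Take $f(z)=\int\theta(ze^{2\pi iu})\eta(u)\,du$, where $\eta$ is a smooth probability density supported in $(0,\varepsilon)$. Then $f'\le1$, and $f\to\theta$ boundedly and pointwise as $\varepsilon\downarrow0$. Passing to the limit proves (2). ∎

### A.2. Fixed spaces

**Lemma A.2.** *Let $k_1\ge\dots\ge k_m\ge1$ and $\mathcal U=\prod_i\mathrm U(k_i)$. For $x$ in a finite set, let $f_x:\mathcal U\to\mathrm U(N_x)$ have the form $f_x(W)=D_x(W)P_x$. Here $P_x$ is constant, and $D_x(W)$ is block diagonal with blocks $W_i^{\pm1}$. Let $a_{ix}$ be the signed number of blocks $W_i^{\pm1}$ in $D_x$. If $(a_{ix})$ has independent rows, then some $W$ satisfies*
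$$\sum_x\dim\operatorname{Fix}f_x(W)\ge\sum_i k_i.$$

*Proof.* Recall that $H^*(\mathrm U(N);\mathbb Q)$ is the exterior algebra on primitive classes $u_1,\dots,u_N$, with $\deg u_p=2p-1$. These classes are compatible with block inclusions.

We first show that, for $k\le N$, the class $u_1\cdots u_k$ vanishes on the open set $O_k=\{U:\dim\operatorname{Fix}U<k\}$. Consider
$$Z=\{(V,U)\in\operatorname{Gr}_k(\mathbb C^N)\times\mathrm U(N):U|_V=1\}.$$
This is a bundle over the Grassmannian with fiber $\mathrm U(N-k)$, and is a closed orientable manifold of dimension $N^2-k^2$. Let $\alpha$ be the Poincaré dual of the image of $[Z]$ in $\mathrm U(N)$. Since the image of $Z$ misses $O_k$, the class $\alpha$ vanishes there.

The self-map $(V,U)\mapsto(V,U^2)$ of $Z$ has degree $2^{N-k}$, while squaring doubles each $u_p$. So only monomials with $N-k$ factors can evaluate nontrivially on $[Z]$. The only such monomial of degree $N^2-k^2$ is $u_{k+1}\cdots u_N$. Hence $\alpha$ is a multiple of $u_1\cdots u_k$.

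The submanifold $\{W\oplus(-I):W\in\mathrm U(k)\}$ meets $Z$ exactly once, at $I\oplus(-I)$. The intersection is transverse: the submanifold supplies the upper diagonal block of the tangent space, the fiber of $Z$ supplies the lower one, and moving $V$ supplies the off-diagonal blocks. Thus $\alpha\ne0$, which proves the assertion.

By independence of the rows, we can choose distinct columns $x_1,\dots,x_m$ successively so that all leading principal minors of $(a_{i,x_l})$ are nonzero. Then $a_{i,x_l}\ne0$ for some $i\le l$, so $N_{x_l}\ge k_l$.

If the lemma fails, the open sets $f_{x_l}^{-1}(O_{k_l})$ cover $\mathcal U$. This forces
$$\prod_{l}f_{x_l}^*(u_1\cdots u_{k_l})=0.$$
On the other hand, primitivity gives $f_x^*u_p=\sum_{i:\,k_i\ge p}a_{ix}u_p^{(i)}$, where $u_p^{(i)}$ comes from the $i$th factor of $\mathcal U$. Group the factors of the product by $p$. Up to sign, the result is the product of all the $u_p^{(i)}$, multiplied by one leading principal minor for each $p$. This is nonzero, a contradiction. ∎

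### A.3. The planar argument

Suppose Theorem E fails. We may assume that the system is finite. Attach to a $K(A,1)$ one 1-cell for each unknown and one 2-cell for each $w_i$. A nontrivial kernel element bounds a disc in this space.

By transversality, the disc may be represented by a *picture*, as in [FR]. This consists of small discs whose boundaries read words $w_i^{\pm1}$, bands pairing letters $x$ with letters $x^{-1}$ on these boundaries, and possibly closed annular bands. The complement maps into $K(A,1)$.

Choose the nontrivial element and its picture so that the union $\Sigma$ of the small discs and bands has the fewest components. It is nonempty. If it were disconnected, a simple closed curve in its complement would enclose some but not all components. If the curve were nontrivial in $A$, we could use the enclosed picture instead. Otherwise we could erase the enclosed picture. So $\Sigma$ is connected. It is not an annular band, because the boundary of such a band maps to the base point.

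Thus $\Sigma$ is a connected planar surface made of discs and bands. Its inner boundary circles read $1\in A$, and its outer circle reads some $g\ne1$.

Each band pairs inverse letters. By nonsingularity, there are equally many *positive* discs reading $w_i$ and *negative* discs reading $w_i^{-1}$, say $k_i$ of each. Ignore the indices with $k_i=0$, and put $k=\sum k_i$. If there are $e$ bands and $q$ boundary circles, then
$$q=2-2k+e. \tag{3}$$

Let $\Omega$ be the set of the $2e$ *slots* where bands meet discs. Let $s\mapsto\bar s$ exchange the two ends of each band. On $\mathbb C^\Omega\otimes\ell^2A$, let $\sigma$ move each slot to the next one around its disc, with weight $\rho(a)$, where $a\in A$ is the coefficient read between them. The boundary circles of $\Sigma$ correspond to the cycles of the permutation that first crosses a band and then moves to the next slot.

The planar dual graph is connected. We can therefore choose real numbers $\beta(s)=-\beta(\bar s)$ whose sum is $-1$ on each inner cycle and $q-1$ on the outer cycle. For $0<\varepsilon<1$, let $\tau$ be the unitary involution $s\mapsto e^{2\pi i\varepsilon\beta(s)}\bar s$. Lemma A.1(4) gives
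$$\ell(\sigma\tau)=\frac{2e-q}2+(q-1)(1-\varepsilon)+\ell\bigl(e^{2\pi i(q-1)\varepsilon}\rho(g)\bigr).$$
By (3) and Lemma A.1(1),
$$\lim_{\varepsilon\downarrow0}\ell(\sigma\tau)=\frac{3e}2-k+\ell(\rho(g)). \tag{4}$$

We now bound $\ell(\sigma\tau)$ from above. Each position of an unknown in $w_i$ determines $k_i$ slots on positive discs and $k_i$ slots on negative discs. Number the discs of each type and sign. For $W\in\prod\mathrm U(k_i)$, define an involution $J_W$ as follows. At each position of $w_i$, it maps the span of the negative slots to the span of the positive slots by $W_i$, and maps back by $W_i^{-1}$.

Negative discs read the positions in reverse order with inverse coefficients, so $J_W\sigma J_W=\sigma^{-1}$. Hence $\sigma J_W$ is an involution. It exchanges the positive and negative halves, so it has trace zero, and $\ell(\sigma J_W)=e/2$.

The scalar matrix $J_W\tau=(J_WJ_I)(J_I\tau)$ preserves the span of the slots reading a given letter. Its restriction to the slots reading $x\in X$ has the form in Lemma A.2, where $a_{ix}$ is the exponent sum of $x$ in $w_i$. Choose $W$ so that these restrictions have fixed spaces of total dimension at least $k$.

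Conjugation by $\tau$ inverts $J_W\tau$, and $\tau$ exchanges the slots reading $x$ with those reading $x^{-1}$. Thus $\dim\operatorname{Fix}(J_W\tau)\ge2k$, and Lemma A.1(3) gives $\ell(J_W\tau)\le e-k$. By subadditivity,
$$\ell(\sigma\tau)\le\ell(\sigma J_W)+\ell(J_W\tau)\le\frac{3e}2-k$$
for every $\varepsilon$. Comparing with (4) gives $\ell(\rho(g))=0$. So $g=1$, a contradiction. ∎
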